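\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Pol}{{\rm Pol}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\bd}{\overline{\Delta}}

\begin{document}
\title{{\bf Growth of Hecke Fields with the Weight for ${\rm U}(3)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a definite unitary group in three variables over $\Q$ and a level. We prove that, for most large weights in a sufficiently narrow cone, most eigenforms have a Hecke field of large degree.
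\end{abstract}

\section{Introduction}

In 1997 Serre [Se] showed that if the weight is fixed and the level tends to infinity, staying prime to a given prime, then the proportion of eigenforms whose Hecke field has degree at most $D$ tends to $0$. Shin and Templier [ST] extended this to classical groups, and Binder (cf. [Bi1], [Bi2]) relaxed the conditions on the level for $\GL(2)$ and for unitary groups. These results rest on the finiteness of the set of Weil $p$-numbers of given weight and bounded degree. This is of no use once the weight moves, and the corresponding problem for fixed level and growing weight has remained open. The fields are expected to be very large, as in Maeda's conjecture (cf. [HM]), but we know of no published result showing that {\it most} eigenforms in a family of fixed level have a large Hecke field. We prove such a result for ${\rm U}(3)$.

Let $E$ be an imaginary quadratic field and $G/\Q$ the unitary group of a definite hermitian space of dimension $3$ over $E$. Let $\cU=\prod\cU_q\subset G(\mathbb{A}_f)$ be a compact open subgroup, so small that $G(\Q)$ acts freely on $G(\mathbb{A}_f)/\cU$, and let $\cX$ be the finite quotient. For a dominant weight $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of $\GL_3$ put
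$$l=\lambda_1-\lambda_2,\qquad k=\lambda_2-\lambda_3 .$$
The space of automorphic forms of level $\cU$ and weight $\lambda$ has dimension $|\cX|\dim V_\lambda$. It has a basis of eigenforms $f$ for the Hecke operators at the {\it good} primes, that is, the primes that split in $E$ and at which $\cU$ is maximal. The eigenvalues of $f$ generate a number field $\Q(f)$, which is contained in the field of rationality of the corresponding automorphic representation. Let $\varrho_D(k,l)$ be the supremum, over $\lambda_3\in\Z$, of the proportion of members of this basis with $[\Q(f):\Q]\le D$.

\begin{teo}\label{main}
Let $D\ge 1$ and $\varepsilon>0$. There is a constant $A_0$, depending only on $D$ and $\varepsilon$, such that for every $A\ge A_0$ and every sufficiently large $l$,
$$\frac{1}{Al}\sum_{Al<k\le 2Al}\varrho_D(k,l)\le\varepsilon .$$
\end{teo}

In particular there are sequences of weights, with $k$ and $l$ both tending to infinity, along which the exact analogue of Serre's theorem holds. This is recorded in the last section.

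\medskip\noindent
{\bf Remark.} The theorem concerns weights with $k/l$ large. We do not prove the analogous statement in every direction of the Weyl chamber. The method gives nothing for $\GL(2)$, because it depends on weight multiplicities being large.

\medskip\noindent
{\bf Notation.} For a prime $p$ we put $\cO=W(\overline{\F}_p)$ and normalize the valuation by $v_p(p)=1$. A bar over a lattice denotes its reduction modulo $p$. We write $L(\xi)$ for the simple $\GL_3$-module of highest weight $\xi$ over $\overline{\F}_p$, and $x^{\underline{i}}=x(x-1)\cdots(x-i+1)$. We denote by $Q$ and $Q^-$ the upper and lower parabolic subgroups with Levi subgroup $\GL_2\times\GL_1$.

If $V$ has highest weight $\xi$, a weight of $V$ has {\it depth} $j$ if its third coordinate is $\xi_3+j$. The sum of the weight spaces of depth $j$ is $V^{(j)}$. Thus $V^{<j}$ is stable under $Q$, and $V^{\ge j}$ is stable under $Q^-$.

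\section{Plan of the Proof}

We will show that $\Q(f)$ has large residue degree at an auxiliary prime $p$ whose size is comparable to the weight. Fix integers $m\ge2$ and $n\ge m+4$, and a real number $0<\gamma<1/10$. A prime $p$ split in $E$ is {\it adapted} to $\lambda$ if
\begin{equation}\label{adapted}
l=p(m-1)+l_0,\quad k=pn+k_0,\qquad (1-\gamma)p\le k_0,\,l_0\le(1-\gamma/2)p .
\end{equation}
Until the final averaging, $p$ is adapted to $\lambda$ and large in terms of $m,n,\gamma,\cU$, and $O(1)$ means bounded in terms of $m$ and $n$.

Write $\lambda=\lambda^0+p\nu$ with $\nu=(n+m-1,n,0)$, and put $L=L(\lambda)$. By Steinberg's theorem we can identify $L$, as a module over $\GL_3(\F_p)$, with $\cE=L(\lambda^0)\otimes L(\nu)$. As $\mu$ runs over the weights of $V_\nu$, all the $\lambda^0+\mu$ lie deep in the upper restricted alcove. So the translation principle ([Ja], II.7) gives
$$\cE=\bigoplus_\mu\sigma_\mu\otimes H_\mu,\qquad \sigma_\mu=L(\lambda^0+\mu),\quad H_\mu=\Hom(\sigma_\mu,\cE),$$
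where $\dim H_\mu$ is the multiplicity of $\mu$ in $V_\nu$. The $\sigma_\mu$ remain simple and distinct over $\GL_3(\F_p)$. Each is the difference of two Weyl modules, so Weyl's formula gives
\begin{equation}\label{dims}
\dim\sigma_\mu\ge(1-4\gamma)p^3,\qquad \dim V_\lambda\le p^3\dim V_\nu .
\end{equation}
Thus $L$ accounts for nearly all of the reduction of $V_\lambda$.

Let $\pi$ be the projection of $\cE$ onto $L(\lambda^0)\otimes L(\nu)^{(0)}$. Because of the Frobenius twist in Steinberg's theorem,
\begin{equation}\label{depth}
L^{(j)}=\pi(\cE^{(j)})\qquad(j<p).
\end{equation}
For $\phi\in H_\mu$ and $\psi\in H_\mu^\vee=\Hom(\cE,\sigma_\mu)$, the map $\psi\pi\phi$ acts on $\sigma_\mu^{(0)}$ by a scalar. Writing this scalar as $\psi(B_\mu\phi)$ defines an endomorphism $B_\mu$ of $H_\mu$.

The proof has four stages. In the first we compute $B_\mu$ and show that most of its eigenvalues usually have large degree over $\F_p$. In the second we show that, on forms with values in $\sigma_\mu\otimes H_\mu$, a Hecke operator at $p$ has leading term $p^s\,T_\mu\otimes B_\mu$. Here $s$ is the depth of $\mu$, and $T_\mu$ is the mod $p$ Hecke operator in weight $\sigma_\mu$. We know nothing about the eigenvalues of $T_\mu$, not even that they are non-zero. To get around this, in the third stage we pass by a congruence to forms of trivial weight and level $p$, and we use their Galois representations to express $T_\mu$ through Hecke operators away from $p$. In the last stage we compare two determinants, and find that most Hecke fields contain an eigenvalue of some $B_\mu$ in a small extension of one of their residue fields.

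For $\GL(2)$ the analogue of $B_\mu$ is a scalar, which appears in slope one in [BGR]. The filtration of the second stage is the analogue of the filtration by powers of $X^pY-XY^p$ used in [BG] and [BGR]. Operators like $B_\mu$ are familiar from dynamical Weyl groups (cf. [EV]). The description of mod $p$ Hecke operators as functions on spaces of local Galois representations is due to Lee [Le] and to Hjelle, Jaburi, Knak, Lee and Wang [HJKLW]; we need a variant that treats two weights at once.

\section{First Stage: the Matrix $B_\mu$}

For $x=(x_1,x_2)$ and $b=(b_1,b_2)$ put $e_x=x_1E_{13}+x_2E_{23}$, $f_b=b_1E_{31}+b_2E_{32}$ and $h(x,b)=[e_x,f_b]$. Then $[h(x,b),f_b]=-2(b\cdot x)f_b$. Hence for $w$ of depth $0$,
\begin{equation}\label{sl2}
e_x^if_b^sw=s^{\underline i}\,f_b^{s-i}\prod_{r=1}^{i}\big(h(x,b)-(s-r)\,b\cdot x\big)w .
\end{equation}
Let $\Pol_s$ be the space of forms of degree $s<p$ in $x$. For a module $W$ over $\GL_2\times\GL_1$ and an integer $c$, define an equivariant endomorphism of $\Pol_s\otimes W$ by
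$$\Sigma^c_W\big((b\cdot x)^sw\big)=\prod_{r=c}^{c+s-1}\big(h(x,b)-r\,b\cdot x\big)w .$$

\begin{lema}\label{eigen}
In characteristic $0$, let $W$ be irreducible of highest weight $\xi$. On the summand of $\Pol_s\otimes W$ of highest weight $(\xi_1-i,\xi_2-s+i,\xi_3+s)$, the operator $\Sigma_W^c$ is the scalar
$$(\xi_1-\xi_3+1-c)^{\underline i}\;(\xi_2-\xi_3-c)^{\underline{s-i}} .$$
\end{lema}

\begin{proof}
Put $d=\xi_1-\xi_2$ and $\kappa=\xi_2-\xi_3-c$, and regard $W$ as a twist of the forms of degree $d$ in a variable $y$ dual to $x$. By the binomial series, $\Sigma^c_W((b\cdot x)^s(z\cdot y)^d)$ is the coefficient of $t^s/s!$ in
$$(1+t\,b\cdot x)^\kappa\big(z\cdot y+t\,(b\cdot z)(x\cdot y)\big)^d .$$
So $\Sigma^c_W=\sum_r\kappa^{\underline{s-r}}(x\cdot y)^r\partial^r/r!$, where $\partial=\sum\partial_{x_j}\partial_{y_j}$. The summand in question consists of the $(x\cdot y)^iF$ with $\partial F=0$. On it $(x\cdot y)^r\partial^r$ is the scalar $i^{\underline r}(s+d-i+1)^{\underline r}$. Vandermonde's identity now gives $\kappa^{\underline{s-i}}(\kappa+d+1)^{\underline i}$.
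\end{proof}

If $V$ is a simple module or a dual Weyl module and $W=V^{(0)}$, then $w\mapsto e_x^sw/s!$ embeds $V^{(s)}$ in $\Pol_s\otimes W$. In this model $e_b$ is the derivative along $b$, and $f_b^sw=\Sigma^0_W((b\cdot x)^sw)$ for $w\in W$. By (\ref{adapted}) and the lemma, $\Sigma_W^0$ is invertible modulo $p$ if the highest weight is $\lambda$ or $\lambda^0$ and $s=O(1)$, and also if it is $\nu$ and $s\le n$. In these cases $V^{(s)}=\Pol_s\otimes W$, and this space is spanned by the $f_b^sw$.

Put $W_0=L(\lambda^0)^{(0)}$ and $W_\nu=L(\nu)^{(0)}$. On $\Pol_s\otimes W_0\otimes W_\nu$ we have the three operators
$$\Sigma_0=\Sigma^0_{W_0},\qquad\Sigma_\nu=\Sigma^0_{W_\nu},\qquad\Sigma_+=\Sigma^{s-1}_{W_0\otimes W_\nu} .$$
By the lemma they are invertible for $s\le n$.

\begin{lema}\label{formula}
Let $\mu$ have depth $s\le n$. Then $H_\mu$ is the multiplicity space of $\sigma_\mu^{(0)}$ in $\Pol_s\otimes W_0\otimes W_\nu$, and on it $B_\mu=\Sigma_\nu\Sigma_+^{-1}$. In particular $B_\mu$ is invertible.
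\end{lema}

\begin{proof}
Use variables $x$ and $y$ for the two factors of $\cE$. The vectors of $\cE^{(s)}$ killed by all $e_b$ are the $F(x-y)$ with $F\in\Pol_s\otimes W_0\otimes W_\nu$. They also form the sum of the $\sigma_\mu^{(0)}\otimes H_\mu$ with $\mu$ of depth $s$, which gives the first claim. The map $\pi$ sends $F(x-y)$ to $F(x)$. So in terms of the contravariant form, $B=\bigoplus 1\otimes B_\mu$ is characterized by
\begin{equation}\label{char}
\langle F(x-y),(BF')(x-y)\rangle=\langle F(x),F'(x)\rangle .
\end{equation}
Define a perfect pairing by $((b\cdot x)^sw,F')=s!\,\langle w,F'(b)\rangle$. For $F=\Sigma_0z$, contravariance shows that the right side of (\ref{char}) is $(z,F')$. It is therefore enough to prove
\begin{equation}\label{gram}
\langle(\Sigma_0z)(x-y),(\Sigma_\nu z')(x-y)\rangle=(z,\Sigma_+z') .
\end{equation}
Take $z=(b\cdot x)^sw$ and $z'=(b'\cdot x)^sw'$, and put $c=b\cdot b'$. Let $h_0$ and $h_\nu$ denote the actions of $h$ on $W_0$ and $W_\nu$. Taylor's formula and (\ref{sl2}) give
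$$(\Sigma_0z)(x-y)=\sum_i(-1)^i\binom si f_b^{s-i}\prod_{r=1}^i\big(h_0(y,b)-(s-r)\,b\cdot y\big)w,$$
with $f_b$ acting on the first factor. There is a symmetric formula for $(\Sigma_\nu z')(y-x)$. Pairing the two, the left side of (\ref{gram}) becomes
$$s!\sum_i\binom si\Big\langle\prod_{r=1}^{i}\big(h_0(b',b)-(s-r)c\big)w,\ \prod_{r=1}^{s-i}\big(h_\nu(b,b')-(s-r)c\big)w'\Big\rangle .$$
The adjoint of $h_0(b',b)$ is $h_0(b,b')$, which commutes with $h_\nu(b,b')$. By Vandermonde's identity the sum is
$$s!\,\Big\langle w,\prod_{r=s-1}^{2s-2}\big(h_0(b,b')+h_\nu(b,b')-rc\big)w'\Big\rangle=(z,\Sigma_+z').\qedhere$$
\end{proof}

We say that $\mu$ is {\it inner} if $\mu=\nu+(-\delta,\delta-s,s)$ with $m-1\le\delta\le s\le n-5$. For inner $\mu$, let $g_\mu$ be the number of distinct eigenvalues of $B_\mu$ whose degree over $\F_p$ exceeds $6D$.

\begin{lema}\label{galois}
There is a non-zero $\Theta\in\Z[n,s,\delta,d]$, depending only on $m$, with the following property. Let $\mu$ be inner and $p\nmid\Theta(n,s,\delta,l)$. As $k_0$ runs over the interval in (\ref{adapted}), the mean of $g_\mu$ is at least $m-6D-o(1)$ for $p\to\infty$.
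\end{lema}

\begin{proof}
{\it Step 1: an algebraic family.} Put $d=l_0$. Up to twist, $\Pol_s\otimes W_0\otimes W_\nu$ is $\Sym^s\otimes\Sym^d\otimes\Sym^{m-1}$. We realize it as the polynomials in $z_1,z_2,z_3$ of degrees at most $s,d,m-1$. Then $H_\mu$ consists of the translation invariant forms of degree $\delta$, and has the basis
$$\phi_i=(z_3-z_1)^i(z_2-z_1)^{\delta-i},\qquad 0\le i\le m-1 .$$
Up to an additive constant, the Casimir operator of two factors of degrees $d_a,d_b$ is
$$C_{ab}=-(z_a-z_b)^2\partial_a\partial_b-(z_a-z_b)(d_b\partial_a-d_a\partial_b).$$
The sum $C_{12}+C_{13}+C_{23}$ is a scalar on $H_\mu$, and
\begin{align*}
C_{13}\phi_i&=i(i-s-m)\phi_i+(\delta-i)(i-m+1)\phi_{i+1},\\
C_{12}\phi_i&=(\delta-i)(\delta-i-s-d-1)\phi_i+i(\delta-i-d)\phi_{i-1}.
\end{align*}
The eigenvalues of $C_{13}$ are $\theta_i=i(i-s-m)$, and those of $C_{23}$ are $\theta_i'=i(i-d-m)$. Put $X=k_0+n-s+2$. By Lemmas \ref{eigen} and \ref{formula}, $B_\mu$ is an $\F_p^\times$-multiple of
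$$\widetilde B=\Psi(C_{13})\,\Psi'(C_{23})^{-1},$$
where $\Psi$ and $\Psi'$ are the interpolation polynomials with
$$\Psi(\theta_i)=\prod_{r<i}\frac{n+m-r}{n-s+r+1},\qquad\Psi'(\theta'_i)=\prod_{r<i}\frac{X+r}{X+d+m-1-r}.$$
From now on we treat $n,s,\delta,d,X$ as indeterminates, so that $\widetilde B$ is an $m\times m$ matrix of rational functions.

{\it Step 2: its characteristic polynomial has Galois group $S_m$.} If we put $X=n/z$ and let $n\to\infty$, then $n(1-\widetilde B)$ specializes to $C_{13}+zC_{23}$. After a change of $z$ and up to scalars, this is the pencil $C_{13}+zC_{12}$. It suffices to show that the eigenvalues of this pencil have monodromy $S_m$. We use level crossings, as in [BW].

Fix general complex numbers $\delta,d$, and let $z$ be small. For $s$ away from the integers the eigenvalues are close to the $\theta_j$, and this labels them. Fix $i\le m-2$, put $z=\tau^2$ and $s+m=2i+1+\tau y$, and rescale the basis so that the entries off the diagonal are $O(\tau)$. At $\tau=0$ the only coincidences are between the eigenvalues labelled $j$ and $2i+1-j$. To first order in $\tau$, the gap within the pair $\{i,i+1\}$ is
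$$\tau\sqrt{y^2+4c_i},\qquad c_i=(\delta-i)(i-m+1)(i+1)(\delta-i-1-d)\neq0 .$$
The other pairs are not coupled to first order, and their gaps are $(2j-2i-1)\tau y$. So for small $\tau$ the squared gap of the pair $\{i,i+1\}$ has a simple zero near $y=2\sqrt{-c_i}$, at which no other gap vanishes. A loop around this zero gives the transposition $(i,i+1)$. These transpositions generate $S_m$.

{\it Step 3: specialization.} Put $\mathbf{k}=\Q(n,s,\delta,d)$. At $X=\infty$ the eigenvalues of $\widetilde B$ are the $\Psi(\theta_i)$, which are distinct elements of $\mathbf k$. Hence the splitting field embeds in $\mathbf k((1/X))$, and is a regular $S_m$-extension of $\mathbf k(X)$. By the Bertini--Noether theorem, we obtain a regular $S_m$-extension of $\F_p(X)$, of bounded genus, for all values of $(n,s,\delta,d)$ in $\F_p$ at which a suitable $\Theta$ does not vanish. We include the denominators of $\widetilde B$ not involving $X$ in $\Theta$, and we note that $d\equiv l\pmod p$.

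By Weil's bound, the Frobenius classes of this extension equidistribute as $X$ runs over an interval much longer than $\sqrt p\log p$ (cf. [KR]). A permutation has on average at most $6D$ points in cycles of length at most $6D$. The lemma follows.
\end{proof}

\section{Second Stage: the Hecke Operator at $p$}

Fix an embedding $\overline\Q\subset\overline\Q_p$. We use the resulting place of $E$ to identify $G(\Q_p)$ with $\GL_3(\Q_p)$ and $\cU_p$ with $K=\GL_3(\Z_p)$. For an open subgroup $K'\subset K$ and a $K'$-module $Y$, let $S_{K'}(Y)$ be the module of functions
$$f:G(\Q)\backslash G(\mathbb A_f)/\cU^p\to Y$$
that are fixed by $K'$ under $(uf)(g)=u\,f(gu)$. Put $S=S_K$. These functors are exact, and $S_{K'}(Y)=S(\Ind_{K'}^KY)$. The $\cO$-algebra $\T$ of Hecke operators at good primes other than $p$ acts on all these modules, and it commutes with all the maps below.

Let $\nabla$ be the dual Weyl module of highest weight $\lambda$ over $\cO$, so that $L\subset\bn$. Then $S(\nabla)$ is a lattice in our space of automorphic forms. Let $P$ and $P^-$ be the inverse images in $K$ of $Q(\F_p)$ and $Q^-(\F_p)$. Let $t={\rm diag}(1,1,p)$, so that $tP^-t^{-1}=P$. We normalize the action of $t$ so that it is $p^j$ on $\nabla^{(j)}$. The operator $T=p^{-\lambda_3}[KtK]$ is the composite
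$$S(\nabla)\subset S_{P^-}(\nabla)\xrightarrow{\ t\ }S_P(t\nabla)\xrightarrow{\ \Tr\ }S(\nabla),$$
where $\Tr$ is the sum over $K/P$. Its eigenvalue $u_f$ on an eigenform $f$ lies in $\Q(f)$.

Let $\Delta\subset\nabla$ be the span of $\GL_3(\cO)\nabla^{(0)}$. By the remarks after Lemma \ref{eigen}, $\Delta^{(j)}=\nabla^{(j)}$ for $j=O(1)$. We also have
\begin{equation}\label{jantzen}
p^3\nabla\subset\Delta,\qquad\text{and }\nabla/(\Delta+p\nabla)\text{ is a quotient of }\bn/L .
\end{equation}
The second claim holds because $\Delta$ contains the highest weight vector. For the first, recall that the map from the Weyl module $H^3(w_0\cdot\lambda)$ to $\nabla$ is a composite of three maps on cohomology, each induced by a map from a Weyl module to a dual Weyl module in rank one ([Ja], II.8). The rank one maps are diagonal, with entries $\binom rj$ where $r<p^2$. So $p$ times the inverse of each is integral, and the image of the composite contains $p^3\nabla$. This image lies in $\Delta$.

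Let $F^j$ be the kernel of the natural map $\bn\to\Ind_{P^-}^K(\bn/\bn^{\ge j})$. By definition $F^j/F^{j+1}$ embeds in $\Ind_{P^-}^K\bn^{(j)}$.

\begin{lema}\label{jets}
We have $F^{n+m+1}=0$. For $1\le N\le n-2$, the map $\bn\to\Ind_{P^-}^K(\bn/\bn^{\ge N})$ is surjective and the map $\Ind_P^K\bd^{<N}\to\bd$ is injective.
\end{lema}

\begin{proof}
The module $\nabla$ consists of the sections of the vector bundle on $\GL_3/Q^-=\mathbb P^2$ with fibre $\nabla^{(0)}$. On the big cell, $\nabla^{(j)}$ consists of vector valued forms of degree $j$, and $j\le k+l$. So $F^j$ is the space of sections vanishing to order $j$ at every point of $\mathbb P^2(\F_p)$. A non-zero polynomial vanishing to order $j$ on $\F_p^2$ has degree at least $pj$, which gives the first claim.

The bundle is the tensor product of the line bundle of degree $k$ with a globally generated bundle. For surjectivity it therefore suffices that forms of degree $k$ can be prescribed modulo order $N$ at all rational points. Given such a point $x$, choose $N+1$ rational lines through $x$, and a second rational point on each. For each of these $N+1$ points take the $p$ rational lines through it that miss $x$, and multiply all of them. The product has degree $(N+1)p$, is non-zero at $x$, and vanishes to order at least $N$ at every other rational point. Since $k-(N+1)p\ge N$, its multiples give every jet at $x$.

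The contravariant dual of $\Delta$ consists of the sections of the bundle whose fibre is the contravariant dual of $\nabla^{(0)}$. This replaces a symmetric power by a divided power, which does not affect global generation. The same argument applies to it, and by duality we obtain the injectivity.
\end{proof}

By (\ref{jantzen}) and the equality of $\Delta$ and $\nabla$ in small depth, we have $t\nabla\subset\Delta$, and $t\nabla^{\ge N}\subset p^N\Delta$ for $N\le n$. So $T$ factors through a map $\Phi:S(\nabla)\to S(\Delta)$. Consider the $P$-module
$$Y_N=(t\nabla+p^N\Delta)/p^N\Delta=\bigoplus_{j<N}p^j\nabla^{(j)}/p^N\nabla^{(j)} .$$
The map $t$ identifies $\bn/\bn^{\ge N}$ with $Y_N/pY_N$, and $p^{N-1}$ identifies $\bd^{<N}$ with $Y_N[p]$. By Lemma \ref{jets}, for $N\le n-2$ the reduction of $\Phi$ modulo $p^N$ is a surjection followed by an injection:
\begin{equation}\label{factor}
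S(\nabla)\twoheadrightarrow S_P(Y_N)\hookrightarrow S(\Delta/p^N\Delta).
\end{equation}
Localizing, and counting the generators of the middle term, we obtain:

\begin{lema}\label{divisors}
Let $\gm$ be a maximal ideal of $\T$ and let $N\le n-2$. The number of elementary divisors of $\Phi:S(\nabla)_\gm\to S(\Delta)_\gm$ that are divisible by $p^N$ is $\dim S(F^N)_\gm$.
\end{lema}

Let $T_\mu$ be the operator on $S(\sigma_\mu)$ that projects the values to $\sigma_\mu^{(0)}$, translates by $t$, and applies $\Tr$. We regard $S(\sigma_\mu)\otimes H_\mu$ as a subspace of $S(L)\subset S(\bn)$.

\begin{lema}\label{leading}
Let $\mu$ have depth $s\le n-3$. Every $\bar x\in S(\sigma_\mu)\otimes H_\mu$ has a lift $x\in S(\nabla)$ such that $Tx\in p^sS(\nabla)$ and $p^{-s}Tx$ reduces to $(T_\mu\otimes B_\mu)\bar x$.
\end{lema}

\begin{proof}
By (\ref{depth}), the components of $\bar x$ in $\bn^{(j)}$ vanish for $j<s$. Its component $\bar x_s$ in $\bn^{(s)}$ is obtained by projecting to $\sigma_\mu^{(0)}\otimes H_\mu$ and applying $\pi$. Let $y\in S_P(L^{\le s})$ be any function whose image in $S_P(L^{(s)})$ is the translate of $\bar x_s$ by $t$. Then $p^sy\in S_P(Y_{s+1})$ and $\bar x$ have the same image in $S_P(Y_{s+1}/p)$. By the surjectivity in (\ref{factor}), some lift $x$ of $\bar x$ maps to $p^sy$. For this lift, $p^{-s}Tx$ is integral and reduces to $\Tr(y)\in S(L)$.

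Let $\psi\in\Hom(\cE,\sigma_{\mu'})$. If $\mu'$ has depth greater than $s$, then $\psi$ kills $L^{\le s}$, so $\psi\,\Tr(y)=0$. If $\mu'$ has depth $s$, then $\psi y$ depends only on $\bar x_s$. Since $\pi$ commutes with the Levi subgroup, $\psi y=0$ for $\mu'\ne\mu$. For $\mu'=\mu$, the definition of $B_\mu$ shows that the component of $\Tr(y)$ in $S(\sigma_\mu)\otimes H_\mu$ is $(T_\mu\otimes B_\mu)\bar x$.

We are still free to change $y$ by an element of $S_P(L^{<s})$. This changes $\Tr(y)$ by an arbitrary element of $S(L')$, where $L'$ is the $K$-module generated by $L^{<s}$. By (\ref{depth}) and the invertibility of the $B_{\mu'}$, the module $L'$ is the sum of all $\sigma_{\mu'}\otimes H_{\mu'}$ with $\mu'$ of depth less than $s$. So we can remove the remaining components.
\end{proof}

\section{Third Stage: Galois Representations}

Fix a maximal ideal $\gm$ of $\T$. We say that $\mu$ is {\it present} if $S(\sigma_\mu)_\gm\ne0$.

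\begin{prop}\label{present}
Suppose that a weight of depth $s$ is present.
\begin{enumerate}
\item At most two weights are present. If there are two, they differ by a root.
\item $S(F^{s+3})_\gm=0$.
\item There is $a_s\in\T$ that acts on $S(\sigma_\mu)_\gm$ as $T_\mu$ if $\mu$ has depth $s$, and as $0$ if $\mu$ has depth $s+1$. For every eigenform $f$ of weight $\lambda$ belonging to $\gm$, the eigenvalue $a_s(f)$ lies in an extension of degree at most $6$ of the closure of $\Q(f)$ in $\overline\Q_p$.
\end{enumerate}
\end{prop}

We first recall the three known results that we need. The cyclotomic character has Hodge--Tate weight $-1$. We write $\omega$ for the Teichm\"uller character and $\omega_6$ for a fundamental character of level $6$, and we put $\eta=(2,1,0)$.

\medskip\noindent
{\bf (A)} To an eigenform $g$ on $G$ is attached a three-dimensional $p$-adic representation of the absolute Galois group of $E$. Its traces of Frobenius at good primes are Hecke eigenvalues, and it satisfies local-global compatibility at $p$ (cf. [Ro], [BLGGT]). Let $\rho_g$ be its restriction to $G_{\Q_p}$.

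Let $I\subset K$ be the upper Iwahori subgroup, and regard $\chi\in\Z^3$ as a character of $I$ through $\omega$. If $g\in S_I(\chi)\otimes\overline\Q_p$, then $\rho_g$ is {\it of type $\chi$}: it is potentially crystalline, with Hodge--Tate weights $0,1,2$ and inertial type $\bigoplus\omega^{-\chi_i}$. Here we assume that these three characters are distinct. The operator $U=[ItI]$ acts on $g$ by the eigenvalue of the crystalline Frobenius, over $\Q_p((-p)^{1/(p-1)})$, on the $\omega^{-\chi_3}$-line.

\medskip\noindent
{\bf (B)} Let $\xi$ be a restricted weight lying sufficiently deep in its alcove, and let $\bar\rho$ be a semisimple representation of $G_{\Q_p}$. Suppose that for every Deligne--Lusztig representation whose reduction contains $L(\xi)$, there is a lift of $\bar\rho$ with Hodge--Tate weights $0,1,2$ and the corresponding tame type. Then on inertia $\bar\rho^\vee\cong\tau(w,\xi'+\eta)$ for some $w\in S_3$ and some dominant $\xi'\uparrow\xi$, where
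$$\tau(w,z)=\bigoplus_{i=1}^3\omega_6^{\sum_{r=0}^5p^rz_{w^r(i)}} .$$
This is the local form of weight elimination ([LLL], sections 3 and 4, and [En] for the genericity of $\bar\rho$), combined with [He], Proposition 6.28.

\medskip\noindent
{\bf (C)} For generic $\chi$, the reduced $p$-torsion free lifting ring of type $\chi$ carries a Breuil--Kisin module with descent data, of height at most $2$. It recovers the universal lifting restricted to the Kummer tower, and its fibre at $u=0$ gives the crystalline Frobenius (cf. [Ki], and [LLLM], sections 2, 3 and 5).

\begin{proof}[Proof of Proposition \ref{present}]
Let $\bar\rho$ be the common semisimplified reduction of the $\rho_g$ with $g$ belonging to $\gm$. Each $\rho_g$ has, after extension of scalars, a lattice with reduction $\bar\rho$.

{\it Proof of (1).} Let $\mu$ be present and put $\xi=\lambda^0+\mu$. By the exactness of $S$ and (A), the hypothesis of (B) holds. Put $\theta=(1,0,-1)$ and $y=\xi-(p-1)\eta$. The vector $\xi'+\eta$ is either $y+p\eta$ or a permutation of $y+p(1,1,1)$. Since $\tau(w,z+pz')=\tau(w,z+wz')$, we find that on inertia
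$$\bar\rho^\vee\cong\tau(w,z),\qquad z=y+(1,1,1)+\epsilon\,w\theta,$$
for some $w\in S_3$ and $\epsilon\in\{0,1\}$. As $\mu$ varies, $z$ moves by $O(1)$. Its coordinates are increasing, with gaps between $\gamma p/3$ and $2\gamma p$. Comparing digits in base $p$, we see that $\bar\rho$ determines $w$ and $z$. This leaves two possibilities for $y$, which differ by $w\theta$. We also see that $\bar\rho$ is multiplicity free.

{\it A deformation ring.} Let $\kappa$ be the extension of degree $6$ of the finite field generated by the Hecke eigenvalues modulo $\gm$. Over $\kappa$, the representation $\bar\rho$ is a sum of distinct absolutely irreducible blocks, so the image of $W(\kappa)[[G_{\Q_p}]]$ is the full block diagonal algebra. Lift its matrix units to $W(\kappa)[[G_{\Q_p}]]$. Let $R$ be the universal ring for liftings of $\bar\rho$ in which these elements act by the standard matrix units. Every $g$ belonging to $\gm$ gives a point of $R$.

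The torus of block scalar matrices acts on $R$. Let $R_0$ be the part of weight zero. A monomial of weight zero in the matrix entries is a product of cycles of entries through the blocks. With the help of the matrix units, each such cycle is the trace of an element of $W(\kappa)[[G_{\Q_p}]]$. Hence $R_0$ is topologically generated over $W(\kappa)$ by traces.

Let $R/J_\chi$ be the reduced $p$-torsion free quotient of type $\chi$. By (C), the Frobenius eigenvalue in (A) is an element $U_\chi\in R/J_\chi$. The torus preserves $J_\chi$ and fixes $U_\chi$, because it does not change the isomorphism class of a point.

{\it Comparing two types.} Let $\chi,\chi'\in\Z^3$ lie within $O(1)$ of $\lambda^0-(p-1)\eta$, and let $R'$ be a non-zero artinian quotient of $R/(p,J_\chi,J_{\chi'})$. We claim that $\chi_3'\le\chi_3+2$ and that, in $R'$,
\begin{equation}\label{compare}
U_\chi=U_{\chi'}\ \text{ if }\chi'_3=\chi_3,\qquad U_\chi=0\ \text{ if }\chi_3'>\chi_3 .
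\end{equation}
Put $v=u^{p-1}$. Choose a basis $e_i$ of the Breuil--Kisin module of type $\chi$ over $R'$ such that the $u^{\chi_i}e_i$ are fixed by the descent data. In the basis $u^{\chi_i}e_i$, Frobenius has matrix $Cv^\chi$, where $v^\chi={\rm diag}(v^{\chi_i})$. Both $C$ and $v^2C^{-1}$ have entries in $R'[[v]]$, the matrix $C(0)$ is lower triangular, and $C_{33}(0)=U_\chi$. We define $C'$ in the same way for $\chi'$.

The two \'etale $\varphi$-modules are isomorphic, so for some $Y\in\GL_3(R'((v)))$,
$$YCv^\chi=C'v^{\chi'}\varphi(Y),\qquad\text{that is,}\qquad Y_{ij}(v^p)=v^{\chi_j-\chi_i'}(C'^{-1}YC)_{ij}.$$
If $Y$ has a pole of order $r>0$, this gives $pr\le r+2+p/2$, which is impossible. So $Y$ is integral, and by symmetry so is $Y^{-1}$. The same equation shows that $Y(0)$ is lower triangular. It follows that $v^{\chi'}\varphi(Y)v^{-\chi}$ is congruent to ${\rm diag}(Y_{ii}(0)v^{\chi'_i-\chi_i})$ modulo $v^3$. Therefore the third columns satisfy
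$$(YC)_{\bullet3}\equiv Y_{33}(0)\,v^{\chi_3'-\chi_3}\,C'_{\bullet3}\pmod{v^3}.$$
The left side is not divisible by $v^3$, since $v^2C^{-1}$ is integral. This gives $\chi_3'\le\chi_3+2$. Finally $(YC)_{33}(0)=Y_{33}(0)U_\chi$ and $Y_{33}(0)$ is a unit, which gives (\ref{compare}).

{\it The type of a weight.} Attach to $\mu$ the vector $\chi=\lambda^0+\mu-(p-1)\eta$. Its third coordinate is $\lambda_3$ plus the depth of $\mu$. The highest weight vector of $\sigma_\mu$ gives surjections
$$S_I(\chi)\twoheadrightarrow S_P(\sigma_\mu^{(0)})\overset{\Tr}{\twoheadrightarrow}S(\sigma_\mu).$$
When $\Tr$ is followed by the projection to $\sigma_\mu^{(0)}$, only the cosets in the big cell survive, and a further translation by $t$ gives $U$. Hence these surjections carry $U$ to $T_\mu$. In particular $J_\chi\ne R$ if $\mu$ is present.

{\it Proof of (2).} Suppose that $S(F^j/F^{j+1})_\gm\ne0$. Then $j\le n+m$ and $S_P(\bn^{(j)})_\gm\ne0$. So $S_I(\chi')_\gm\ne0$ for the highest weight $\chi'$ of some constituent of $\bn^{(j)}$ under $\GL_2(\F_p)\times\F_p^\times$. Now $\bn^{(j)}$ is a twist of $\Sym^j\otimes\Sym^l$, and under $\GL_2(\F_p)$ the module $\Sym^l$ has a filtration with quotients
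$$\Sym^{l_0}\otimes\Sym^{m-1},\qquad{\det}^{l_0+1}\otimes\Sym^{p-2-l_0}\otimes\Sym^{m-2}.$$
We may change $\chi'$ modulo $p-1$ and exchange its first two coordinates without changing the type. After doing so, $\chi'$ lies within $O(1)$ of $\lambda^0-(p-1)\eta$, and $\chi'_3=\lambda_3+j$. Comparing it with the type of a present weight of depth $s$, with $R'=\kappa$, gives $j\le s+2$.

{\it Proof of (3).} By (1), there are at most two present weights of depth $s$ or $s+1$. By (\ref{compare}) and the Chinese remainder theorem there is $a\in R$ such that, for each of their types $\chi$, we have $a\equiv U_\chi$ (depth $s$) or $a\equiv0$ (depth $s+1$) modulo $(p,J_\chi)$. Taking parts of weight zero, we may assume that $a\in R_0$, and that $a-U_\chi$, respectively $a$, lies in the image of $pR_0$ in $R/J_\chi$.

Let $\T'$ be the image of $\T$ in the endomorphisms of the sum of $S(\nabla)_\gm$ and these $S_I(\chi)_\gm$. It is reduced, and finite free over $\cO$. Since $R_0$ is generated by traces, Chebotarev's theorem shows that evaluation at the eigenforms defines a homomorphism $R_0\to\T'$. Let $a_s\in\T$ lift the image of $a$. By (A), it acts on $S_I(\chi)_\gm/p$ as $U$ or as $0$, and hence on $S(\sigma_\mu)_\gm$ as required. Finally $a_s(f)$ lies in the closed ring generated by $W(\kappa)$ and the traces of $\rho_f$, which gives the last assertion.
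\end{proof}

\section{Last Stage: Counting}

\begin{prop}\label{count}
If $p$ is adapted to $\lambda$ and large, then
$$1-\varrho_D(k,l)\ \ge\ \frac{1}{\dim V_\nu}\sum_{\mu\ {\rm inner}}g_\mu\ -\ 44m\gamma .$$
\end{prop}

\begin{proof}
Fix $\gm$, and put
$$M=S(\nabla)_\gm,\qquad r_\mu=\dim S(\sigma_\mu)_\gm,\qquad e=\dim S(\bn/L)_\gm .$$
Let $s$ be the depth of a present inner weight. Let $r'$ be the sum of $r_\mu\dim H_\mu$ over the $\mu$ of depth $s+1$. By Proposition \ref{present}(1), no weight of greater depth is present.

{\it An upper bound.} Let $p^{d_i}$ be the elementary divisors of $\Phi$ on $M$. By Lemma \ref{divisors} and Proposition \ref{present}(2), we have $d_i\le s+2$ for all $i$. For $j\le s+2$, the module $F^j\cap L$ contains no $\sigma_\mu$ with $\mu$ of depth less than $j$, because $B_\mu$ is invertible. So at most $r'+e$ of the $d_i$ exceed $s$, and at most $e$ of them exceed $s+1$. By (\ref{jantzen}), $S(\nabla/\Delta)_\gm$ has length at most $3e$. Hence
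\begin{equation}\label{upper}
v_p(\det T|_M)\le\sum_i\min(d_i,s)+r'+5e .
\end{equation}

{\it A lower bound.} Let $\beta\in\overline\F_p^\times$, with a lift $\tilde\beta\in\cO$. For $c\in\cO$ consider the operator
$$Z=T-p^s\tilde\beta a_s-p^{s+1}c$$
on $M$. Let $r(s,\beta)$ be the sum of the $r_\mu$ over those inner $\mu$ of depth $s$ for which $\beta$ is an eigenvalue of $B_\mu$. The subspace
$$\bigoplus_{{\rm depth}\ s}S(\sigma_\mu)_\gm\otimes\ker(B_\mu-\beta)\ \oplus\bigoplus_{{\rm depth}\ s+1}S(\sigma_\mu)_\gm\otimes H_\mu$$
of $M/pM$ has dimension at least $r(s,\beta)+r'$. By Lemma \ref{leading} and Proposition \ref{present}(3), each of its elements has a lift $x\in M$ with $Zx\in p^{s+1}M$. So at least $r(s,\beta)+r'$ elementary divisors of $Z$ are divisible by $p^{s+1}$. Also $Z\equiv T\pmod{p^s}$, and $T$ factors through $\Phi$. Therefore
\begin{equation}\label{lower}
v_p(\det Z)\ge\sum_i\min(d_i,s)+r'+r(s,\beta).
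\end{equation}

{\it Comparison.} Since $\cO$ has infinite residue field, we can choose $c$ so that the eigenvalue of $Z$ on each eigenform $f$ has valuation $\min\{v_p(u_f-p^s\tilde\beta a_s(f)),\,s+1\}$. Subtracting (\ref{upper}) from (\ref{lower}) gives
$$\sum_f\Big(\min\{v_p(u_f-p^s\tilde\beta a_s(f)),\,s+1\}-v_p(u_f)\Big)\ \ge\ r(s,\beta)-5e .$$
A term of this sum is positive only if
\begin{equation}\label{good}
s\le v_p(u_f)<s+1\quad\text{and}\quad \frac{u_f}{p^sa_s(f)}\ \text{ is a unit with reduction }\beta,
\end{equation}
and then it is at most $1$. So at least $r(s,\beta)-5e$ eigenforms belonging to $\gm$ satisfy (\ref{good}). No eigenform satisfies (\ref{good}) for two different pairs $(s,\beta)$. If $\beta$ has degree greater than $6D$ over $\F_p$, then (\ref{good}) and Proposition \ref{present}(3) force $[\Q(f):\Q]>D$.

At most $2m$ pairs $(s,\beta)$ have $r(s,\beta)\neq0$. So at least $\sum_{\mu\ {\rm inner}}g_\mu r_\mu-10me$ eigenforms belonging to $\gm$ have $[\Q(f):\Q]>D$. We now sum over $\gm$. The $r_\mu$ add up to $|\cX|\dim\sigma_\mu$, and the $e$ add up to $|\cX|(\dim V_\lambda-\dim L)$. The proposition follows from (\ref{dims}). Note that $g_\mu$ does not depend on $\lambda_3$.
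\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $m$ with $6D/m\le\varepsilon/16$, and then $\gamma$ with $44m\gamma\le\varepsilon/16$. Let $\Theta$ be as in Lemma \ref{galois}. We have $\dim V_\nu=mn^2/2+O_m(n)$, and there are $n^2/2+O_m(n)$ inner weights. For large $n$, the polynomial $\Theta(n,s,\delta,\cdot)$ is identically zero for only $O_m(n)$ of them.

Suppose that $p\nmid\Theta(n,s,\delta,l)$ for all the other inner weights. By Lemma \ref{galois} and Proposition \ref{count}, the mean of $\varrho_D(pn+k_0,l)$ over the $k_0$ in (\ref{adapted}) is at most
\begin{equation}\label{mean}
6D/m+44m\gamma+O_m(1/n)+o(1)\ \le\ \varepsilon/4,
\end{equation}
provided that $n\ge n_0(D,\varepsilon)$ and that $p$ is large in terms of $n$.

Take $A_0=\max(n_0+1,20/\gamma)$, and fix $A\ge A_0$. For large $l$, let $\mathcal P$ be the set of primes split in $E$ with
$$\frac{l}{m-\gamma/2}\le p\le\frac{l}{m-\gamma}.$$
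These primes satisfy the condition on $l$ in (\ref{adapted}). For $Al<k\le2Al$, the integer $n=\lfloor k/p\rfloor$ lies in the fixed range $[n_0,2Am]$. So only finitely many polynomials $\Theta(n,s,\delta,\cdot)$ occur. Those that are not identically zero have non-zero values at $l$, of size polynomial in $l$. These values have a bounded number of prime factors in $\mathcal P$, and we remove those primes from $\mathcal P$.

For a given $k$, the quotient $k/p$ ranges over an interval of length at least $A\gamma/2\ge10$. The prime $p$ is adapted when the fractional part of $k/p$ lies in $[1-\gamma,1-\gamma/2]$. By the prime number theorem in arithmetic progressions, this holds for at least $\gamma|\mathcal P|/4$ primes of $\mathcal P$, uniformly in $k$, once $l$ is large.

For a given $p$, the $k$ to which $p$ is adapted lie in at most $Al/p+2$ intervals, each containing at most $\gamma p/2+1$ integers. These intervals contain at most $\gamma Al$ integers in all, and (\ref{mean}) holds on each of them. Counting the pairs $(k,p)$ in both ways,
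$$\frac{\gamma|\mathcal P|}{4}\sum_{Al<k\le2Al}\varrho_D(k,l)\ \le\ |\mathcal P|\cdot\gamma Al\cdot\frac\varepsilon4 .\qedhere$$
\end{proof}

\section{Two Consequences}

\begin{coro}
There is a sequence of weights with $k\to\infty$ and $l\to\infty$ along which, for every $D$, the proportion of eigenforms of level $\cU$ with $[\Q(f):\Q]\le D$ tends to $0$.
\end{coro}

\begin{proof}
For each $i$, Theorem \ref{main} gives $k_i,l_i\ge i$ with $\varrho_i(k_i,l_i)\le1/i$. Since $\varrho_D\le\varrho_i$ for $D\le i$, this sequence works.
\end{proof}

Such weights are not exceptional: they make up most of an open cone.

\begin{coro}
For every $D$ and $\varepsilon>0$ there is $A$ such that, for all large $x$, the mean of $\varrho_D(k,l)$ over the pairs with $0\le Al<k\le x$ is at most $\varepsilon$.
\end{coro}

\begin{proof}
Take $A=A_0(D,\varepsilon/3)$, and cut the cone into the regions $2^iAl<k\le2^{i+1}Al$. By Theorem \ref{main}, the $i$-th region contributes at most $(\varepsilon/3+o(1))\,x^2/(2^{i+1}A)$ to the sum. The regions with $i\ge i_0$ contain $O(2^{-i_0}x^2/A+x)$ pairs. The total number of pairs is asymptotic to $x^2/(2A)$, so the upper limit of the mean is at most $2\varepsilon/3$.
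\end{proof}

\section{Bibliography}

\noindent
[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Local-global compatibility for $l=p$, II}, Ann. Sci. \'Ec. Norm. Sup. {\bf 47} (2014) 165--179

\noindent
[BW] Bender, C., Wu, T. T., {\it Anharmonic oscillator}, Phys. Rev. {\bf 184} (1969) 1231--1260

\noindent
[BGR] Bhattacharya, S., Ghate, E., Rozensztajn, S., {\it Reductions of Galois representations of slope $1$}, J. Algebra {\bf 508} (2018) 98--156

\noindent
[Bi1] Binder, J., {\it Fields of rationality of cusp forms}, arXiv:1502.00976

\noindent
[Bi2] Binder, J., {\it Fields of rationality of automorphic representations: the case of unitary groups}, arXiv:1605.09659

\noindent
[BG] Buzzard, K., Gee, T., {\it Explicit reduction modulo $p$ of certain two-dimensional crystalline representations}, Int. Math. Res. Not. (2009) 2303--2317

\noindent
[En] Enns, J., {\it On weight elimination for $\GL_n(\Q_{p^f})$}, arXiv:1711.11533

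\noindent
[EV] Etingof, P., Varchenko, A., {\it Dynamical Weyl groups and applications}, Adv. Math. {\bf 167} (2002) 74--127

\noindent
[He] Herzig, F., {\it The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. {\bf 149} (2009) 37--116

\noindent
[HM] Hida, H., Maeda, Y., {\it Non-abelian base change for totally real fields}, Pacific J. Math. {\bf 181} (1997) 189--217

\noindent
[HJKLW] Hjelle, E. O., Jaburi, L., Knak, R., Lee, Hao, Wang, S., {\it Functions on irreducible components of the Emerton--Gee stack}, arXiv:2306.00141

\noindent
[Ja] Jantzen, J. C., {\it Representations of algebraic groups}, second edition, A.M.S. (2003)

\noindent
[Ki] Kisin, M., {\it Potentially semi-stable deformation rings}, J. Amer. Math. Soc. {\bf 21} (2008) 513--546

\noindent
[KR] Kurlberg, P., Rosenzweig, L., {\it The Chebotarev density theorem for function fields -- incomplete intervals}, arXiv:1901.06751

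\noindent
[LLL] Le, D., Le Hung, B. V., Levin, B., {\it Weight elimination in Serre-type conjectures}, Duke Math. J. {\bf 168} (2019) 2433--2506

\noindent
[LLLM] Le, D., Le Hung, B. V., Levin, B., Morra, S., {\it Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. {\bf 212} (2018) 1--107

\noindent
[Le] Lee, Heejong, {\it Spectral mod $p$ Satake isomorphism for $\GL_n$}, arXiv:2402.14011

\noindent
[Ro] Rogawski, J., {\it Automorphic representations of unitary groups in three variables}, Annals of Math. Studies {\bf 123}, Princeton U. P. (1990)

\noindent
[Se] Serre, J.-P., {\it R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. {\bf 10} (1997) 75--102

\noindent
[ST] Shin, S. W., Templier, N., {\it On fields of rationality for automorphic representations}, Compositio Math. {\bf 150} (2014) 2003--2053

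\end{document}
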